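\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\CO{{\cal O}}
\def\CP{{\cal P}}
\def\CS{{\cal S}}
\def\CT{{\cal T}}
\def\CX{{\cal X}}
\def\CY{{\cal Y}}
\def\fo{{\mathfrak o}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\la{\lambda}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PGL{{\rm PGL}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Class Numbers of Orders in Totally Real Quartic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

For an order $\CO$ in a number field write $D(\CO)$ for the absolute value of its discriminant, $R(\CO)$ for its regulator and $h(\CO)$ for the number of classes of invertible ideals. Sarnak \cite{Sar} discovered that class numbers can be summed on their own once the orders are arranged by regulator. For real quadratic orders he obtained
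$$
\sum_{R(\CO)\le x}h(\CO)\sim\frac{e^{2x}}{2x}.
$$
The corresponding sum for complex cubic orders is asymptotic to $e^{3x}/3x$, by Deitmar \cite{De02} and Deitmar and Hoffmann \cite{DH}. Deitmar and Pavey \cite{DP} found the asymptotic $e^{4x}/8x$ for a weighted sum over totally complex quartic orders, subject to local conditions and excluding fields with a real quadratic subfield. These are the three cases of unit rank one, in which the regulator is the length of a closed geodesic.

In higher rank the regulator is the volume of a torus. Let $\CX_n=\PGL_n(\Z)\backslash\PGL_n(\R)$ be the space of lattices in $\R^n$ up to scaling, and let $H$ be the full diagonal subgroup of $\PGL_n(\R)$. The periodic $H$-orbits project to the compact maximal flats of the locally symmetric space. They come from ideal classes of totally real orders of degree $n$, and with a suitable Haar measure the volume of an orbit is the regulator of its order. Oh \cite{Oh} proved that in any locally symmetric space of nonpositive curvature and finite volume there are finitely many compact maximal flats of bounded volume. The problem of counting them appears in \cite{Go}. The prime geodesic theorems of higher rank (\cite{De04}, \cite{DGS}, \cite{DL}) concern a different quantity, since they order by the size of a single unit.

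One can also ask where these orbits lie. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV11} proved the folklore conjecture that in $\CX_3$ the orbits of volume at most $x$ become equidistributed as $x\to\infty$. For $n=4$, the preprint \cite{OA} proves equidistribution of the packets of invertible ideal classes in fields without a quadratic subfield.

In this paper we consider all totally real quartic orders, so that the unit rank is three. We determine the order of growth of the logarithm of the class number sum, and we show that equidistribution is false in $\CX_4$. The limit distribution exists nevertheless, and it is governed by the golden ratio $\ph=(1+\sqrt5)/2$.

Let $h^*(\CO)\ge h(\CO)$ be the number of classes of all fractional ideals of $\CO$, invertible or not. Put
$$
\pi(x)=\sum_{R(\CO)\le x}h(\CO),\qquad \pi^*(x)=\sum_{R(\CO)\le x}h^*(\CO).
$$
Here and in the rest of the introduction $\CO$ runs through the isomorphism classes of orders in totally real quartic fields.

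\begin{theorem}\textnormal{(Main Theorem)}\label{main}
As $x\to\infty$,
$$
(1+o(1))\sqrt{\frac{x}{\log\ph}}\ \le\ \log\pi(x)\ \le\ \log\pi^*(x)\ \le\ \Big(\frac{27}{20}+o(1)\Big)\sqrt{\frac{x}{\log\ph}}.
$$
Moreover, there is $c>0$ such that the orders which do not contain $\ph$ contribute $O\big(e^{-c\sqrt x}\pi(x)\big)$ to $\pi^*(x)$.
\end{theorem}

Let $\CY_1\subset\CX_4$ be the set of lattices stable under ${\rm diag}(\ph,\ph,1-\ph,1-\ph)$. Permuting the coordinates gives two further sets $\CY_2$ and $\CY_3$. Each $\CY_i$ is a closed orbit of $\GL_2(\R)\times\GL_2(\R)$ and carries an invariant probability measure $m_i$. It has dimension $7$, whereas $\CX_4$ has dimension $15$.

\begin{theorem}\label{dist}
The number of periodic $H$-orbits in $\CX_4$ of volume at most $x$ lies between $\pi(x)$ and $24\pi^*(x)$. Let $\mu_x$ be the sum of their volume measures, normalised to have mass one. Then in the weak-$*$ topology
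$$
\mu_x\longrightarrow\frac13(m_1+m_2+m_3)\qquad(x\to\infty).
$$
The same holds if all orbits are given equal mass.
\end{theorem}

For higher moments the constant in the exponent can be found exactly. The same is true of the constant in the inequality $R\gg(\log D)^2$ of Cusick \cite{Cu} and Silverman \cite{Si}.

\begin{theorem}\label{mom}
For every real $r\ge1+\sqrt2$ we have
$$
\log\sum_{R(\CO)\le x}h(\CO)^r\sim r\sqrt{\frac{x}{\log\ph}}.
$$
Furthermore $\displaystyle\liminf_{D(\CO)\to\infty}\frac{R(\CO)}{(\log D(\CO))^2}=\frac{\log\ph}4$.
\end{theorem}

The concentration survives the local conditions imposed in \cite{DP}. For a finite set $S$ of primes let $\pi_S(x)$ be the part of $\pi(x)$ coming from orders which are maximal at every $p\in S$, in fields with only one place above each $p\in S$.

\begin{theorem}\label{loc}
We have $\log\pi_S(x)\asymp_S\sqrt x$. There are $c>0$ and finitely many real quadratic orders, depending on $S$, such that the quartic orders containing none of them contribute $O\big(e^{-c\sqrt x}\pi_S(x)\big)$.
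\end{theorem}

Let us describe the proof, which uses no trace formula. In Section \ref{s1} we fix a real quadratic field and attach to a quadratic order over it an integral point on a cubic surface of Markoff type. Multiplying two coordinates of this point by units produces orders of almost minimal regulator. A typical example is generated over $\Z[\ph]$ by a root $\theta$ of
$$
X^2-(1+\ph^{2n}-\ph^{-2n})X+\ph^{2n},
$$
for which both $\theta$ and $\theta-1$ are units. Biquadratic fields with explicit units built from recurrence sequences were studied by Katayama \cite{Ka}. The lower bound for the relative regulator is an argument of Remak's type, compare \cite{BM}.

In Section \ref{s2} we count the orders. Two elementary estimates, in the manner of Estermann \cite{Es}, give the upper bound with $\sqrt2$ in place of $27/20$. This does not suffice to separate $\Q(\sqrt5)$ from $\Q(\sqrt2)$. For that we need a constant below
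$$
\sqrt{\log(1+\sqrt2)/\log\ph}=1.3533\ldots
$$
We reach it by the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form of Heath-Brown \cite{HB}, and with Salberger's device \cite{Sal} of changing a composite modulus one prime at a time. The gain comes from applying the method to the cluster monomials of the surface, in the sense of \cite{FZ}, instead of ordinary monomials. Section \ref{s3} contains the proofs of the four theorems.

The limits of the result should be stated. We do not obtain an asymptotic formula for $\pi(x)$, and we do not close the gap between $1$ and $27/20$. We conjecture that $1$ is correct. Our lower bounds concern orders. To prove them for maximal orders one would have to control the square factors of an exponentially growing sequence of discriminants.

\section{Quadratic Orders over a Real Quadratic Field}\label{s1}

In this section and the next, $k$ is a fixed real quadratic field with ring of integers $\fo$ and absolute values $|\cdot|_1$, $|\cdot|_2$. Let $\eta$ be a fundamental unit with $|\eta|_1>1$ and put $R_k=\log|\eta|_1$. We write $N(y)=|y|_1|y|_2$, and $N\fb$ for the norm of an ideal. The \emph{size} of an algebraic number is the largest absolute value of its conjugates. Implied constants may depend on $k$ and on $\ep>0$, but those in expressions $e^{O(L)}$ do not depend on $\ep$.

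\subsection{Preliminaries}

By a \emph{relative order} we mean an order $\CO\supset\fo$ in a totally real quadratic extension $K$ of $k$, taken up to $k$-isomorphism. We shall use the following standard facts.

\begin{proposition}\label{facts}
(a) A relative order $\CO$ with $D=D(\CO)$ is contained in $O(D^\ep)$ orders, and
$$
h(\CO)R(\CO)\gg D^{1/2-\ep},\qquad h^*(\CO)\ll D^{1/2+\ep}.
$$

(b) A rectangle in $k\otimes\R=\R^2$ of area $A$, with sides parallel to the axes, contains $O(1+A/N\fb)$ elements of any residue class modulo an ideal $\fb$.

(c) For $s\in\fo^\times$, the congruences $y^2\equiv s$ and $y^2\equiv4s$ have $O((N\fb)^\ep)$ solutions modulo $\fb$.

(d) In a field of degree at most four, a non-zero algebraic integer of size $e^{O(L)}$ has $O(e^{\ep L})$ divisors of size $e^{O(L)}$, uniformly in the field.
\end{proposition}

\prf
(a) We have $\CO=\fo+{\mathfrak f}\CO_K$ for an ideal $\mathfrak f$ of $\fo$. The orders containing $\CO$ correspond to the divisors of $\mathfrak f$, and every fractional ideal of $\CO$ is invertible over one of them. If $\chi$ is the character of $K/k$, then
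$$
h(\CO)R(\CO)=h(\CO_K)R(\CO_K)\,N{\mathfrak f}\prod_{\fp\mid{\mathfrak f}}\Big(1-\frac{\chi(\fp)}{N\fp}\Big).
$$
Now apply the Brauer--Siegel theorem and the bound $R(\CO)\gg1$.

(b) A rectangle of area less than $N\fb$ contains at most one element of the class.

(c) There are at most two solutions modulo a power of an odd prime, and $O(1)$ modulo a power of a prime above $2$.

(d) There are $O(e^{\ep L})$ ideal divisors. Two admissible generators of one ideal differ by a unit whose logarithmic embedding has length $O(L)$. By Northcott's theorem the number of such units is $O(L^3)$, uniformly in the field.
\qed

\subsection{The lattice of relative units}

Fix a set of integral ideals, including $\fo$, which represent the ideal classes of $k$. A relative order can be written $\CO=\fo\oplus\fa\omega$ with $\fa$ in this set. Let $\theta\mapsto\bar\theta$ be the conjugation of $K/k$ and put
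$$
\Delta=(\omega-\bar\omega)^2,\qquad d=d(\CO)=\tfrac12\log N(\Delta)-\log4,\qquad u(\theta)=\frac{\theta-\bar\theta}{\omega-\bar\omega}.
$$
The relative discriminant of $\CO$ is the integral ideal $\fa^2\Delta$. Hence $\fa$ and $\Delta$ determine $\CO$, and $D(\CO)\asymp e^{2d}$. For $\theta\in\CO$ we have $u(\theta)\in\fa$, and $u(\theta)=0$ only if $\theta\in\fo$.

Extend the two absolute values to $K$. For $\theta\in\CO^\times$ define
$$
y_v=\tfrac12\log|\theta/\bar\theta|_v,\qquad \la(\theta)=(y_1+y_2,\ y_1-y_2).
$$
We give $\R^2$ the maximum norm, so that $\|\la(\theta)\|=|y_1|+|y_2|$. Since $\theta\bar\theta\in\fo^\times$, we have
\begin{equation}\label{usize}
|u(\theta)|_v\le X_v(\theta):=\frac{2\max(|\theta|_v,|\bar\theta|_v)}{|\Delta|_v^{1/2}},
\qquad X_1(\theta)X_2(\theta)=e^{\|\la(\theta)\|-d}.
\end{equation}

\begin{lemma}\label{reg}
Suppose $d>0$. Then $\la$ maps $\CO^\times/\fo^\times$ isomorphically onto a lattice of covolume $R(\CO)/R_k$, whose non-zero vectors have norm at least $d$. In particular $R(\CO)\ge R_kd^2$.
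\end{lemma}

\prf
If $\theta\notin\fo^\times$, then $N(u(\theta))\ge1$, so $\|\la(\theta)\|\ge d$ by (\ref{usize}). The logarithmic embedding of a unit has the form $(y_0+y_1,y_0-y_1,-y_0+y_2,-y_0-y_2)$. Its first three entries depend on $(y_0,y_1,y_2)$ with determinant $\pm2$, and $\eta$ corresponds to $(R_k,0,0)$. The map $(y_1,y_2)\mapsto\la$ also has determinant $\pm2$, which gives the covolume. The last assertion is Minkowski's theorem.
\qed

We call a basis $\la_1,\la_2$ of a plane lattice \emph{reduced} if $\la_1$ is a shortest non-zero vector and $\la_2$ is shortest in $\la_2+\Z\la_1$. We write $\ell=\|\la_1\|$ and $\ell'=\|\la_2\|$. After applying a symmetry of the square and possibly changing the sign of $\la_2$, we have
\begin{equation}\label{normal}
\la_1=(\ell,\sigma\ell),\qquad \la_2+j\la_1=(p_j,\ \rho+\sigma p_j),\qquad p_j=p_0+j\ell,
\end{equation}
where $0\le\sigma\le1$ and $\rho\ell$ is the covolume. Minkowski's theorem gives $\ell\le\rho$. So some $p_j$ lies in $[-\rho,0]$, and therefore
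\begin{equation}\label{mink}
\ell\le\ell'\le\rho.
\end{equation}

Now let $\theta_1,\theta_2\in\CO^\times$ be multiplicatively independent modulo $\fo^\times$, and put
$$
s_i=\theta_i\bar\theta_i,\quad t=\theta_1+\bar\theta_1,\quad a=u(\theta_1),\quad c_j=u(\theta_2\theta_1^j),\quad b=c_0,\quad c=c_1.
$$
The numbers $a$ and $c_j$ are non-zero elements of $\fo$. Directly from the definitions,
\begin{equation}\label{rel}
t^2-4s_1=a^2\Delta,\qquad c_{j+1}+s_1c_{j-1}=tc_j,\qquad a\theta_2=c-b\bar\theta_1.
\end{equation}
Taking the norm of the last equation, we obtain
\begin{equation}\label{markoff}
c^2-tbc+s_1b^2=s_2a^2.
\end{equation}

\subsection{Orders of almost minimal regulator}

The inequality $R\ge R_kd^2$ is nearly attained in every congruence class.

\begin{proposition}\label{family}
Let $\fo[\omega]$ be a relative order and $M$ a positive integer. For all large $L$ there is a relative order $\CO'=\fo[\omega']$ such that the minimal polynomials of $\omega$ and $\omega'$ over $k$ are congruent modulo $M$, and
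$$
R(\CO')\le R_kL^2,\qquad D(\CO')\asymp e^{2L},\qquad h(\CO')\gg e^{(1-\ep)L}.
$$
Here the implied constants may also depend on $\omega$ and $M$.
\end{proposition}

\prf
Choose $\theta_1,\theta_2\in\fo[\omega]^\times$ as above and write $\theta_1=z+a\omega$. Let $\xi$ be a positive power of $\eta$ with $\xi\equiv1\pmod{Ma^2bc}$. For large $n$ put
$$
b'=\xi^nb,\qquad c'=\xi^{-n}c,\qquad t'=\frac{c'^2+s_1b'^2-s_2a^2}{bc}.
$$
By (\ref{markoff}) we have $t'\in\fo$ and $t'\equiv t\pmod{Ma^2}$. The polynomial
$$
f(X)=X^2-\frac{t'-2z}{a}X+\frac{z^2-t'z+s_1}{a^2}
$$
becomes the minimal polynomial of $\omega$ when $t'$ is replaced by $t$. So it lies in $\fo[X]$ and satisfies the required congruence. Let $\CO'=\fo[X]/(f)$, let $\omega'$ be the class of $X$, and put
$$
\theta_1'=z+a\omega',\qquad \theta_2'=\frac{c'-b'\bar\theta_1'}{a}=\frac{c'-b'(t'-z)}{a}+b'\omega'.
$$
The last numerator is congruent modulo $a$ to $c-b(t-z)$, which is divisible by $a$ because $\theta_2\in\fo[\omega]$. Thus $\theta_2'\in\CO'$. The element $\theta_1'$ has trace $t'$ and norm $s_1$, and $\theta_2'$ has norm $s_2$. So both are units.

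Put $y=n\log|\xi|_1$. We have $|t'|_v\asymp e^{2y}$ for $v=1,2$. Hence the discriminant $(t'^2-4s_1)/a^2$ of $f$ is totally positive and has norm $\asymp e^{8y}$. Above each $v$ choose the real embedding for which $|\theta_1'|_v\asymp e^{2y}$. The formula for $\theta_2'$ gives $|\bar\theta_2'|_1\asymp e^{3y}$ and $|\theta_2'|_2\asymp e^{y}$. If $f$ had a root in $k$, then $\theta_2'$ would map to a unit of $\fo$ with absolute values $\asymp e^{\pm3y}$ and $\asymp e^{\pm y}$, which is impossible for large $n$. Therefore $\CO'$ is a relative order, with $d(\CO')=4y+O(1)$ and
$$
\la(\theta_1')=(4y,0)+O(1),\qquad\la(\theta_2')=(-2y,-4y)+O(1).
$$
Lemma \ref{reg} gives $R(\CO')\le R_k(4y+C)^2$ for a constant $C$. Take the largest $n$ with $4y+C\le L$ and apply Proposition \ref{facts}(a).
\qed

\section{Counting Orders of Bounded Regulator}\label{s2}

Our aim in this section is the following proposition.

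\begin{proposition}\label{upper}
Let the sums run over the relative orders with $R(\CO)\le R_kL^2$.

(a) We have $\sum h^*(\CO)\ll e^{(\sqrt2+\ep)L}$.

(b) For $r\ge1+\sqrt2$ we have $\sum h^*(\CO)^r\ll_r e^{(r+\ep)L}$.

(c) If $k$ has class number one, then $\sum h^*(\CO)\ll e^{(1.35+\ep)L}$.
\end{proposition}

We assume throughout that $L$ is large in terms of $k$ and $\ep$.

\subsection{Two elementary bounds}

The suborder $\fo[\CO^\times]$ of $\CO$ has the same regulator as $\CO$ and at least as many ideal classes. By Lemma \ref{reg} its discriminant is $O(e^{2L})$, so it lies in $O(e^{\ep L})$ orders. We may therefore restrict the sums to orders with $\CO=\fo[\CO^\times]$. We may also assume $d\ge1$, which excludes finitely many orders.

For each remaining order we fix the extensions of the absolute values, the ideal $\fa$, the element $\omega$, and units $\theta_1,\theta_2$ whose images under $\la$ form a reduced basis. Multiplying by units of $\fo$, we arrange that $|\Delta|_1\asymp|\Delta|_2$ and that $s_1,s_2$ lie in a fixed finite set. By Lemma \ref{reg} and (\ref{mink}),
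\begin{equation}\label{range}
1\le d\le\ell\le\ell'\le L^2/\ell.
\end{equation}

Two orders have the same \emph{type} if they have the same $\fa,s_1,s_2$ and the logarithms of
$$
|\theta_1|_v,\quad|\theta_2|_v,\quad|a|_v,\quad|\Delta|_v\qquad(v=1,2)
$$
have the same integer parts. These logarithms are $O(L^2)$, so there are $L^{O(1)}$ types. If $d\ge L/2$ they are $O(L)$.

Let $\CT$ be the set of orders of one type. We fix a member of $\CT$ and let $d$, $\ell$, $\ell'$ and $\la_i=\la(\theta_i)$ refer to it. For the other members these quantities change by $O(1)$. For bounded $j$, the numbers $X_v(\theta_2^{\pm1}\theta_1^j)$ in (\ref{usize}) change by bounded factors. By Proposition \ref{facts}(a), our task is to bound $e^{rd}|\CT|$, where $r=1$ in (a) and (c).

\begin{lemma}\label{first}
We have $|\CT|\ll e^{\ep L}(e^{L-d}+e^d)$.
\end{lemma}

\prf
By (\ref{rel}), the pair $(a,t)$ determines the order. Throughout $\CT$ we have $N(a)\asymp A$ for some $A$ with $1\le A\le e^{L-d}$, and there are $O(A)$ choices of $a$. Fix one. At the place $v$ we have $0<t^2-4s_1=a^2\Delta$, which confines $t$ to two intervals of length $O(|a^2\Delta|_v^{1/2})$. So $t$ lies in four rectangles of area $O(Ae^d)$. In addition $t^2\equiv4s_1$ modulo $(a\fa^{-1})^2$. By Proposition \ref{facts}(b) and (c) there are $O(A^\ep(1+e^d/A))$ choices of $t$.
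\qed

\begin{lemma}\label{second}
If $d\ge L/2$, then $|\CT|\ll e^{\ell+\ell'-2d+\ep L}$.
\end{lemma}

\prf
By (\ref{usize}) there are $O(e^{\ell-d})$ choices of $a$ and $O(e^{\ell'-d})$ choices of $b$. Equations (\ref{rel}) and (\ref{markoff}) give
$$
s_1b^2-s_2a^2=s_1c_{-1}c\ne0.
$$
By Proposition \ref{facts}(d) there are $O(e^{\ep L})$ choices of $c$. Then (\ref{markoff}) determines $t$.
\qed

We can now prove parts (a) and (b) of Proposition \ref{upper}. By (\ref{range}) we have $\ell+\ell'\le d+L^2/d$. So, up to a factor $O(e^{\ep L})$, the quantity $e^{rd}|\CT|$ is at most
$$
\begin{cases}
e^{L+(r-1)d}&\text{if }d\le L/2,\\
e^{(r+1)d}&\text{if }L/2\le d\le L/\sqrt2,\\
e^{(r-1)d+L^2/d}&\text{if }L/\sqrt2\le d\le L.
\end{cases}
$$
The last exponent is convex in $d$. Hence all three exponents are at most $L\max\big(r,(r+1)/\sqrt2\big)$. This equals $\sqrt2L$ for $r=1$ and $rL$ for $r\ge1+\sqrt2$.

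For part (c) we must show that
\begin{equation}\label{goal}
|\CT|\ll e^{1.35L-d+\ep L}.
\end{equation}
The two lemmas give this if $d\le0.675L$ or $\ell+\ell'-d\le1.35L$. \emph{For the rest of the section we divide $d,\ell,\ell',\la_1,\la_2$ by $L$.} The lattice then has covolume at most one, and the remaining case is
\begin{equation}\label{bad}
0.675<d\le\ell,\qquad \ell+\ell'-d>1.35.
\end{equation}
We put
$$
\delta=\frac{1.35-d}2,\qquad w_j=\|\la_2+j\la_1\|-d.
$$
In this notation (\ref{goal}) reads $|\CT|\ll e^{(2\delta+\ep)L}$, and (\ref{usize}) bounds $N(c_j)$ by a multiple of $e^{w_jL}$.

\subsection{A lemma on plane lattices}

\begin{lemma}\label{geom}
Assume (\ref{bad}). Then $\ell<0.854$, $d<0.741$, and $w_j>1.35-\ell$ for all $j$. Moreover:

(a) For some $j$ the number $w=\max(w_j,w_{j+1})$ satisfies $w+2(\ell-d)\le3\delta-0.03$.

(b) We have $\displaystyle\delta^2\sum_{j\in\Z}\frac1{w_jw_{j+1}}\ge1.005$.
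\end{lemma}

\prf
We use the coordinates (\ref{normal}), so that $\ell\le\ell'\le\rho\le1/\ell$. From (\ref{bad}),
$$
d+1/d\ \ge\ \ell+1/\ell\ \ge\ \ell+\ell'\ >\ 1.35+d\ >\ 2.025.
$$
This gives $\ell<0.854$ and $d<1/1.35<0.741$. Also $w_j\ge\ell'-d>1.35-\ell$.

Next we show that $\sigma\le1/5$. Some $p_j$ lies in $(-\ell',\ell-\ell']$. As $|p_j|<\ell'$, we must have $\rho+\sigma p_j\ge\ell'$. Hence
$$
\sigma\le\frac{\rho-\ell'}{\ell'-\ell}\le\frac{1/\ell+\ell-2.025}{2.025-2\ell}\le\frac15.
$$
The last inequality says $5/\ell+7\ell\le12.15$. It holds at $\ell=0.675$ and $\ell=0.854$, and so in between by convexity.

(a) The interval $[-\rho,2\ell-\rho]$ contains two consecutive $p_j$. By convexity the corresponding vectors have norm at most $\max(\rho,\ 0.8\rho+0.4\ell)$. Therefore
$$
w+d+2\ell\le\max(1/\ell+2\ell,\ 0.8/\ell+2.4\ell)<3,
$$
as one checks at the same two endpoints. Finally $3\delta-(3-3d)=1.5d-0.975>0.03$.

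(b) Let $W(p)=\max(|p|,\rho+\sigma p)-d$, so that $w_j=W(p_j)$. This function is piecewise linear, with slopes $-1,\sigma,1$ and corners at $p_\pm=\pm\rho/(1\mp\sigma)$. Its values at the corners are $W_\pm=\rho/(1\mp\sigma)-d$. They are positive since $\rho\ge\ell'>1.17$.

If $W$ is linear on $[p,p']$, then $\int_p^{p'}W^{-2}=(p'-p)/(W(p)W(p'))$. Thus
$$
\int_\R W^{-2}=\frac{p_+-p_-}{W_+W_-}+\frac1{W_+}+\frac1{W_-}.
$$
In the same way the integral over $[p_j,p_{j+1}]$ equals $\ell/(w_jw_{j+1})$ unless this interval contains a corner. It cannot contain both, since $p_+-p_-\ge2\ell$. If it contains $p_\pm$ at distances $z,z'$ from its left and right ends, the integral exceeds $\ell/(w_jw_{j+1})$ by
$$
\frac{z}{w_jW_\pm}+\frac{z'}{w_{j+1}W_\pm}-\frac{\ell}{w_jw_{j+1}}
=\frac{(1\mp\sigma)zz'}{W_\pm w_jw_{j+1}}\le\frac\tau{W_\pm},
$$
where $\tau=0.3\,\ell^2/(1.35-\ell)^2<1$. We also have
$$
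\frac{p_+-p_-}{W_+W_-}=\frac{2\rho}{(\rho-d)^2-\sigma^2d^2},\qquad
\frac1{W_+}+\frac1{W_-}=\frac{2(\rho-d)+2\sigma^2d}{(\rho-d)^2-\sigma^2d^2}.
$$
Neither expression increases if we first replace $\sigma$ by $0$ and then $\rho$ by $1/\ell$. It follows that
$$
\sum_j\frac1{w_jw_{j+1}}\ge\frac2{(1-d\ell)^2}+\frac{2(1-\tau)}{1-d\ell}.
$$
With $g=(1.35-d)/(1-d\ell)$ this becomes
$$
2\delta^2\sum_j\frac1{w_jw_{j+1}}\ \ge\ G:=g^2+g(1-\tau)(1.35-d).
$$
For fixed $\ell$ the function $g$ is monotone in $d\in[0.675,\ell]$. Hence
$$
g\ge\min\Big(\frac{0.675}{1-0.675\,\ell},\ \frac{1.35-\ell}{1-\ell^2}\Big).
$$
Both entries increase with $\ell$ in our range, and so does $\tau$. Using also $d\le\min(\ell,0.741)$, we get the following lower bounds.
$$
\begin{array}{c|cccc}
\ell & g & 1-\tau & 1.35-d & G\\ \hline
{[0.675,\,0.70]} & 1.23 & 0.65 & 0.65 & 2.03\\
{[0.70,\,0.73]} & 1.27 & 0.58 & 0.62 & 2.06\\
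{[0.73,\,0.78]} & 1.32 & 0.43 & 0.60 & 2.08\\
{[0.78,\,0.854]} & 1.42 & 0 & 0.60 & 2.01
\end{array}
$$
In every case $G\ge2.01$.
\qed

\subsection{Auxiliary curves}

From now on $k$ has class number one, so $\fa=\fo$. We replace $\theta_2$ by $\theta_2^{\pm1}\theta_1^j$, with the same sign and the same bounded $j$ for all members of $\CT$, so that Lemma \ref{geom}(a) holds with $w=\max(w_0,w_1)$.

The module $\fo+\fo\theta_1+\fo\theta_2=\fo+(a,b)\omega$ is a ring stable under conjugation. It therefore contains $\CO^\times$, and so it equals $\CO$. Hence $b$ is prime to $a$. The same argument applied to $\theta_1$ and $\theta_1\theta_2$ shows that $c$ is prime to $a$. By (\ref{rel}) and its conjugate we have $c\equiv b\bar\theta_1$ and $c\equiv b\theta_1$ modulo $a\CO$, whence
\begin{equation}\label{cong}
c^2\equiv s_1b^2\pmod a.
\end{equation}

We now fix $a$ and write $N(a)=e^{\alpha L}$. Then $0\le\alpha\le\ell-d+O(1/L)$. In particular $\alpha<0.18<\delta$ and $\alpha<w$. Let $\CS\subset\fo^2$ be the set of pairs $(b,c)$ coming from members of $\CT$ with this value of $a$. By (\ref{rel}) and (\ref{markoff}), distinct orders give distinct values of $t$ and distinct points of $\CS$. There are $O(e^{\alpha L})$ values of $a$ in the type, so it suffices to prove
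\begin{equation}\label{goal2}
|\CS|\ll e^{(2\delta-\alpha+6\ep)L}.
\end{equation}

Define elements of $\fo[Y^{\pm1},Z^{\pm1}]$ by
$$
{\bf t}=\frac{Z^2+s_1Y^2-s_2a^2}{YZ},\qquad C_0=Y,\quad C_1=Z,\quad C_{j+1}+s_1C_{j-1}={\bf t}\,C_j.
$$
At a point of $\CS$ they take the values $t$ and $c_j$, which lie in $\fo$. Induction in both directions gives
\begin{equation}\label{exch}
C_j^2-C_{j+1}C_{j-1}=s_1^{j-1}s_2a^2.
\end{equation}

\begin{lemma}\label{indep}
The Laurent polynomials $C_j^mC_{j+1}^n$, with $j\in\Z$, $m\ge1$ and $n\ge0$, are linearly independent over $k$.
\end{lemma}

\prf
Let $U,V$ be indeterminates, let $E=a/(U-s_1U^{-1})$, and substitute
$$
Y=E\,(V-s_2V^{-1}),\qquad Z=E\,(UV-s_1s_2U^{-1}V^{-1}).
$$
Then ${\bf t}=U+s_1U^{-1}$ and $C_j=E\,(U^jV-s_1^js_2U^{-j}V^{-1})$. The term of highest degree in $V$ of $C_j^mC_{j+1}^n$ is $(EV)^{m+n}U^{j(m+n)+n}$. Since $0\le n<m+n$, the two exponents determine $j$, $m$ and $n$.
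\qed

\begin{lemma}\label{aux}
Let $\fq$ be an ideal with $N\fq\ge e^{\delta L}$. Let $\CS'\subset\CS$ consist of points which are congruent modulo $\fq$ and whose coordinates are prime to $\fq$. Then some non-zero $F\in\fo[Y,Z]$, of absolutely bounded degree and with coefficients of size $e^{O(L)}$, vanishes on $\CS'$.
\end{lemma}

\prf
We have $w_j\asymp1+|j|$. By Lemma \ref{geom}(b) there is an absolute constant $J_0$ such that $\Sigma=\sum_{|j|\le J_0}1/(w_jw_{j+1})$ satisfies $\delta^2\Sigma\ge1.004$. Give $C_j^mC_{j+1}^n$ the weight $mw_j+nw_{j+1}$. Let $F_1,\dots,F_I$ be the elements of Lemma \ref{indep} with $|j|\le J_0$ and weight at most $T$, and let $\Omega$ be the sum of their weights. Counting lattice points in triangles gives
$$
I=\tfrac12\Sigma T^2+O(T),\qquad \Omega=\tfrac13\Sigma T^3+O(T^2).
$$
Let $\nu$ be the least possible sum of the degrees of $I$ distinct monomials in two variables. Then
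$$
\nu=\tfrac13(2I)^{3/2}+O(I)=\tfrac13\Sigma^{3/2}T^3+O(T^2).
$$
So we can take for $T$ an absolute constant such that $\delta\nu\ge\Omega+1$.

For points $P_1,\dots,P_I$ of $\CS'$ consider $\det(F_i(P_{i'}))\in\fo$. Applying (\ref{usize}) at both places, we see that its norm is $O(e^{\Omega L})$. For $\fp\mid\fq$, each $F_i$ has a power series expansion about $P_1$ with $\fp$-integral coefficients, and this converges at all points of $\CS'$. When the determinant is expanded multilinearly, only terms involving $I$ distinct monomials survive. Hence the determinant is divisible by $\fq^\nu$. This ideal has norm at least $e^{(\Omega+1)L}$, so the determinant vanishes.

Thus the matrix $(F_i(P))$, $P\in\CS'$, has rank less than $I$. By Cramer's rule a non-trivial linear combination of the $F_i$, with coefficients in $\fo$ of size $e^{O(L)}$, vanishes on $\CS'$. It is non-zero by Lemma \ref{indep}. Multiplying by a power of $YZ$ gives $F$.
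\qed

By a \emph{curve} we shall mean the zero set of a $k$-irreducible factor of such a polynomial $F$. By Gelfond's inequality for heights of factors, each curve has an irreducible equation with coefficients in $\fo$ of size $e^{O(L)}$. We fix one for each curve.

\begin{lemma}\label{low}
An absolutely irreducible curve $\Gamma$ of degree at most two contains $O(e^{\ep L})$ points of $\CS$.
\end{lemma}

\prf
Suppose first that $\Gamma$ is a conic with two points at infinity. Over an extension of $k$ of degree at most two its equation takes the form $l_1l_2=\gamma$ with $\gamma\ne0$. Here $l_1,l_2$ are affine forms with independent linear parts, and all coefficients are algebraic integers of size $e^{O(L)}$. The claim follows from Proposition \ref{facts}(d).

Otherwise $\Gamma$ is a line or a parabola, and we may assume that it meets $\CS$. There is a linear form $z$ in $Y,Z$, with coefficients in $\fo$ of size $e^{O(L)}$, such that $Y$ and $Z$ are polynomials in $z$ on $\Gamma$. Then ${\bf t}=f_1(z)/f_2(z)$ on $\Gamma$, where $f_1,f_2\in\fo[z]$ are coprime over $k$, of bounded degree, and have coefficients of size $e^{O(L)}$.

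If $f_2$ is not constant, then its value at a point of $\CS$ divides that of $f_1$, and hence divides their resultant. Proposition \ref{facts}(d) leaves $O(e^{\ep L})$ values of $z$.

If $f_2$ is constant, then all the $C_j$ restrict to polynomials in $z$. These are non-zero because $c_j\ne0$. Choose $j$ with $\deg C_j$ minimal. By (\ref{exch}), $C_{j-1}$ and $C_{j+1}$ have the same degree as $C_j$. The recurrence then shows that ${\bf t}$ is constant on $\Gamma$, so $\Gamma$ contains just one point of $\CS$.
\qed

\begin{lemma}\label{high}
Let $\fq$ be a squarefree ideal prime to $a$, with $N\fq\ge e^{(\delta-\alpha)L}$. Let $\Gamma$ be a curve of degree $\kappa\ge3$, and let $(b,c)\in\CS\cap\Gamma$ be a point at which, for each $\fp\mid\fq$, some first partial derivative of the equation of $\Gamma$ is prime to $\fp$. Then only $O(1)$ points of $\CS\cap\Gamma$ are congruent to $(b,c)$ modulo $a\fq$.
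\end{lemma}

\prf
At the points in question each of the functions $Y'=(Y-b)/a$ and $Z'=(Z-c)/a$ takes values in $\fo$. These values lie in a rectangle centred at $0$ of area $O(e^{(w-\alpha)L})$. Write the equation of $\Gamma$ in terms of $Y',Z'$, and take the monomials of degree at most $T$ which are not divisible by its leading monomial in a graded order. They are linearly independent on $\Gamma$. Their number is $I=\kappa T+O(1)$, and the sum of their degrees is $\kappa T^2/2+O(T)$. So the determinant of their values at $I$ of our points has norm
$$
\ll_T\exp\big(L\,((w-\alpha)\kappa T^2/2+O(T))\big).
$$
For $\fp\mid\fq$, Hensel's lemma expresses one of $Y',Z'$ on these points as a $\fp$-integral power series in the other. Hence the determinant is divisible by $\fq^{I(I-1)/2}$, which has norm at least
$$
\exp\big(L\,((\delta-\alpha)\kappa^2T^2/2+O(T))\big).
$$
By Lemma \ref{geom}(a), $\kappa(\delta-\alpha)-(w-\alpha)\ge3\delta-w-2\alpha\ge0.02$. So all these determinants vanish if $T$ is a sufficiently large constant. The points therefore lie on a curve of degree at most $T$ which has no component in common with $\Gamma$, and B\'ezout's theorem applies.
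\qed

\subsection{Varying the modulus}

We now prove (\ref{goal2}). Choose a set $\CP$ of $\lceil C/\ep\rceil$ prime ideals with norms between $e^{\ep L}$ and $2e^{\ep L}$, where $C$ is a large constant and $\ep<1$. A non-zero element of $\fo$ of size $e^{O(L)}$ is divisible by $O(1/\ep)$ of them. Put $J=\lceil(\delta-\alpha)/\ep\rceil$.

For $P=(b,c)\in\CS$ let $\CP_P$ be the set of primes in $\CP$ which do not divide $abc$. For $Q\subset\CP_P$, the \emph{$Q$-class} of $P$ is the set of points of $\CS$ congruent to $P$ modulo $a\prod_{\fp\in Q}\fp$. By (\ref{cong}) and Proposition \ref{facts}(c), the set $\CS$ meets $O(e^{(\alpha+\ep)L})$ residue classes modulo $a$. So the number of pairs consisting of a set $Q$ with $|Q|\le J+1$ and a $Q$-class is
\begin{equation}\label{classes}
\ll e^{(\alpha+\ep)L}e^{2(J+1)\ep L}\le e^{(2\delta-\alpha+5\ep)L}.
\end{equation}

To each such pair with $|Q|=J$ we attach a polynomial as in Lemma \ref{aux}. For $P\in\CS$ and $Q\subset\CP_P$ with $|Q|=J$, choose a curve $\Gamma_Q(P)$ through $P$ defined by a factor of the polynomial attached to the $Q$-class of $P$. There are four kinds of points.

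(i) \emph{The curve $\Gamma_Q(P)$ depends on $Q$.} Any two $J$-element subsets of $\CP_P$ can be joined by exchanging one prime at a time. So $\Gamma_Q(P)\ne\Gamma_{Q'}(P)$ for some $Q,Q'$ with $|Q\cup Q'|=J+1$. Given $Q$, $Q'$ and the $(Q\cup Q')$-class of $P$, there are $O(1)$ possibilities for the two curves, and by B\'ezout's theorem $O(1)$ for $P$.

In the other three cases the curve $\Gamma=\Gamma_Q(P)$ is independent of $Q$.

(ii) \emph{The point $P$ is singular on $\Gamma$.} Each curve has $O(1)$ singular points.

(iii) \emph{The point $P$ is non-singular and $\deg\Gamma\le2$.} Having a non-singular $k$-rational point, $\Gamma$ is absolutely irreducible. By Lemma \ref{low} each such curve contributes $O(e^{\ep L})$ points.

(iv) \emph{The point $P$ is non-singular and $\deg\Gamma\ge3$.} Some partial derivative of the equation of $\Gamma$ takes a non-zero value of size $e^{O(L)}$ at $P$. If $C$ is large enough, there is a $J$-element set $Q\subset\CP_P$ none of whose primes divides this value. Given this $Q$ and the $Q$-class of $P$, there are $O(1)$ possibilities for $\Gamma=\Gamma_Q(P)$, and by Lemma \ref{high} there are $O(1)$ for $P$.

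In each case the number of points is at most $O(e^{\ep L})$ times the bound (\ref{classes}). This proves (\ref{goal2}). As $\ep$ is arbitrary, (\ref{goal}) follows and the proof of Proposition \ref{upper} is complete.
\qed

\section{Comparing Flats and Orders}\label{s3}

\subsection{Reduction to a quadratic subfield}

Let $\CO$ now be any order in a totally real quartic field $K$. Let $\mu(\CO)$ be the least maximum norm of a non-zero vector in the logarithmic embedding of $\CO^\times$.

\begin{lemma}\label{short}
We have $R(\CO)\gg\mu(\CO)(\log D(\CO))^2$ with an absolute constant. For each $r\ge1$ there is a constant $C_r$ such that, for all $M>0$,
$$
\sum_{R(\CO)\le x,\ \mu(\CO)\ge M}h^*(\CO)^r\ll_r\exp\big(C_r\sqrt{x/M}\big).
$$
\end{lemma}

\prf
Let $\mu=\mu_1\le\mu_2\le\mu_3$ be the successive minima of the unit lattice. Then $\mu_1\gg1$ and $R(\CO)\gg\mu_1\mu_2^2$. Independent units $\ep_1,\ep_2$ attaining the first two minima generate $K$, because proper subfields have unit rank at most one. So four of the elements $\ep_1^i\ep_2^j$, $0\le i,j\le3$, are linearly independent over $\Q$. Their discriminant bounds $D(\CO)$, whence $\log D(\CO)\ll\mu_2$.

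The number of quartic fields of discriminant at most $D$ and their class numbers are $D^{O(1)}$. If $f=[\CO_K:\CO]$, then every fractional ideal $I$ of $\CO$, including $\CO$ itself, lies between $f\CO_KI$ and $\CO_KI$. The group $(\Z/f\Z)^4$ has at most $f^{16}$ subgroups. Hence the number of orders of discriminant at most $D$ and their class numbers $h^*$ are also $D^{O(1)}$. The second assertion now follows from the first.
\qed

Suppose next that $\mu(\CO)<M$. Then $\CO$ contains one of finitely many units other than $\pm1$. If this unit has degree four, there are only finitely many possibilities for $\CO$. Otherwise $\CO\cap k$ is one of finitely many real quadratic orders, for some subfield $k$ of $K$.

\begin{lemma}\label{sub}
Fix an order in a real quadratic field $k$, with fundamental unit $\zeta>1$, and put $L=\sqrt{x/\log\zeta}$. Then the three bounds of Proposition \ref{upper} hold for the sums over totally real quartic orders $\CO$ with $R(\CO)\le x$ which meet $k$ in this order.
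\end{lemma}

\prf
Write $\CO\cap k=\Z+f\fo$ and $\zeta=\pm\eta^m$. Then $\CO'=\fo\CO$ is a relative order. Every fractional ideal $I$ of $\CO$ satisfies $f\fo I\subset I\subset\fo I$. So each $\CO'$ arises from $O_f(1)$ orders $\CO$, and $h^*(\CO)\ll_f h^*(\CO')$. The index of $\CO^\times$ in $\CO'^\times$ is at least $m$, and therefore $R(\CO')\le x/m=R_kL^2$.
\qed

\subsection{Class numbers of orders in totally real quartic fields}

Put $L_0=\sqrt{x/\log\ph}$.

\medskip
\noindent{\bf Proof of the Main Theorem: }
Proposition \ref{family} for $k=\Q(\sqrt5)$ gives $\pi(x)\gg e^{(1-\ep)L_0}$. By Lemma \ref{short} we can fix $M$ so large that the orders with $\mu(\CO)\ge M$ contribute $O(e^{L_0/2})$ to $\pi^*(x)$. With finitely many exceptions, the other orders belong to finitely many families as in Lemma \ref{sub}.

The smallest quadratic units greater than one are
$$
\ph<1+\sqrt2<\ph^2<\frac{3+\sqrt{13}}2.
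$$
The unit $\ph^2=\ph+1$ is not fundamental in any order. The fields $\Q(\sqrt5)$ and $\Q(\sqrt2)$ have class number one. By Lemma \ref{sub}, the family with fundamental unit $\zeta$ contributes $O(e^{(\beta+\ep)L_0})$, where
$$
\beta=\begin{cases}
1.35&\text{if }\zeta=\ph,\\[2pt]
1.35\sqrt{\log\ph/\log(1+\sqrt2)}<0.998&\text{if }\zeta=1+\sqrt2,\\[2pt]
\sqrt{2\log\ph/\log\zeta}<0.9&\text{otherwise.}
\end{cases}
$$
This gives the upper bound. It also shows that the orders not containing $\ph$ contribute $O(e^{0.999L_0})$, and comparison with the lower bound completes the proof.
\qed

\noindent{\bf Proof of Theorem \ref{mom}: }
The order of Proposition \ref{family} alone contributes $\gg e^{(r-\ep)L_0}$ to the $r$-th moment. For large $M$ the orders with $\mu(\CO)\ge M$ contribute $O(e^{L_0})$. Each of the finitely many remaining families contributes $O(e^{(r+\ep)L_0})$, by Lemma \ref{sub} and the inequality $\zeta\ge\ph$.

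The orders of Proposition \ref{family} also show that the lower limit is at most $\frac14\log\ph$. For large $M$, orders with $\mu(\CO)\ge M$ satisfy $R(\CO)\ge(\log D(\CO))^2$. In each remaining family, Lemma \ref{reg} applied to $\fo\CO$ gives
$$
R(\CO)\ge\log\ph\cdot\big(\tfrac12\log D(\CO)-O(1)\big)^2
$$
when $D(\CO)$ is large.
\qed

\noindent{\bf Proof of Theorem \ref{loc}: }
In view of the Main Theorem we may assume that $S$ is not empty. Choose a real quadratic field $k$ in which every $p\in S$ is inert. By the Chinese remainder theorem there is a monic quadratic polynomial over $\fo$ which is irreducible modulo each $p\in S$. Adding a large multiple of $\prod_{p\in S}p$ to its middle coefficient makes its discriminant totally positive.

Apply Proposition \ref{family} to a root of this polynomial, with modulus $\prod_{p\in S}p$. For the resulting orders $\CO'/p\CO'$ is a field whenever $p\in S$, so $p$ is inert and $\CO'$ is maximal at $p$. Hence
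$$
(1+o(1))\sqrt{x/R_k}\le\log\pi_S(x)\le\log\pi(x)\ll\sqrt x.
$$
For large $M$, Lemma \ref{short} shows that the orders with $\mu(\CO)\ge M$ contribute $O\big(\exp(\frac12\sqrt{x/R_k})\big)$. All but finitely many of the others contain one of finitely many real quadratic orders.
\qed

\subsection{The distribution of periodic orbits}

We recall two known results. The first is the description of the periodic $H$-orbits in $\CX_4$ (\cite{ELMV09}, Corollary 4.4; \cite{ELMV11}, \S2.1). They are the orbits $\iota(I)H$, where $I$ is a lattice in a totally real quartic field $K$ and $\iota:K\to\R^4$ is given by an ordering of the four embeddings. The volume of the orbit is the regulator of the multiplier ring of $I$. The isomorphism class of this ring is an invariant of the orbit, and for fixed $K$ and $\iota$ the orbit determines the class of $I$.

The second is Duke's theorem over number fields, in the following form (\cite{ELMV11}, Theorem 4.6). \emph{Let $k$ be a number field with adele ring $\mathbb A$. If a sequence of homogeneous toral subsets of $\PGL_2(k)\backslash\PGL_2({\mathbb A})$ has discriminants tending to infinity, then every weak-$*$ limit of their natural probability measures is a probability measure invariant under the image of $\SL_2({\mathbb A})$.} This applies to non-maximal orders as well.

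\medskip
\noindent{\bf Proof of Theorem \ref{dist}: }
An order $\CO$ is the multiplier ring of at least $h(\CO)$ and at most $24h^*(\CO)$ orbits. This proves the first assertion. The volumes of the orbits lie between a positive constant and $x$. So, for either weighting, the Main Theorem shows that the orbits whose order does not contain $\ph$ have total mass $o(1)$.

A field containing $\ph$ has exactly two roots of $X^2-X-1$. Hence each of the other orbits lies in exactly one $\CY_i$. Since $\mu_x$ is invariant under permutations of the coordinates, it remains to show that the orbits in $\CY_1$ become equidistributed with respect to $m_1$.

Let $k=\Q(\sqrt5)$ and $\fo=\Z[\ph]$. As $\fo$ is a principal ideal domain, the lattices in $\CY_1$ are free $\fo$-modules, and
$$
\CY_1=\GL_2(\fo)\backslash\GL_2(\R)^2/\R^\times.
$$
The centre of $\GL_2(\R)^2/\R^\times$ lies in $H$. By the unit theorem it acts on $\CY_1$ through a compact group. The quotient is
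$$
\overline\CY=\PGL_2(\fo)\backslash\PGL_2(\R)^2=\PGL_2(k)\backslash\PGL_2({\mathbb A})/\PGL_2(\hat\fo).
$$
Averaging test functions over this compact group, we see that it is enough to prove equidistribution in $\overline\CY$.

A lattice whose multiplier ring is a relative order $\CO$ is an invertible ideal of $\CO$. So the periodic orbits in $\CY_1$ fall into packets $\{\iota(I)H:[I]\in{\rm Pic}(\CO)\}$, and all orbits of a packet have the same weight. The image of a packet in $\overline\CY$ is the projection of the homogeneous toral set attached to $\CO$ and $\iota$ (see \cite{ELMV11}, \S\S5--6). Its torus is diagonal at the real places, and its discriminant tends to infinity with $D(\CO)$.

By Duke's theorem, any limit of the packet measures as $D(\CO)\to\infty$ is a probability measure on $\overline\CY$ invariant under $\SL_2(\R)^2$. This group acts transitively on $\overline\CY$, because the units of $\fo$ take all four signatures. So the packet measures converge to the invariant probability measure. There are only finitely many packets of bounded discriminant, and their mass under $\mu_x$ tends to zero. The theorem follows.
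\qed

The lower bound in the Main Theorem comes from a single order, and Theorem \ref{mom} shows that such an order already gives the correct exponent for the higher moments. We expect the same for the first moment.

\begin{conjecture}
As $x\to\infty$ we have $\log\pi(x)\sim\sqrt{x/\log\ph}$.
\end{conjecture}

\end{document}
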